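\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cV{\mathcal V}
\def\cP{\mathcal P}
\def\fm{\mathfrak m}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Foulon's rigidity theorem in positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed reversible Finsler manifold with parallel positive curvature is a Riemannian locally symmetric space of rank one. Foulon proved the corresponding theorem in negative curvature, and the case of constant positive curvature is due to Bryant and Kim--Min. The proof has two steps. First, without assuming reversibility, we show that the curvature is either constant or has the eigenvalues of a complex, quaternionic or octonionic projective space. Then we bound the Holmes--Thompson volume from below using the cohomology of the space of geodesics, and the Busemann volume from above using the geodesic flow. The two bounds force equality in the Blaschke--Santal\'o inequality. When the curvature is not constant, it is enough that the geodesics be reversible.
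\end{abstract}

\section{Introduction and main results}

This paper is about Finsler manifolds whose curvature is positive and parallel along geodesics. For background we refer to \cite{BCS}, and to \cite{Besse} for manifolds all of whose geodesics are closed.

A Riemannian locally symmetric space can be defined in two equivalent ways: the geodesic reflections are local isometries, or the curvature is parallel. In Finsler geometry the two conditions are very different. The first is rigid even locally. It forces a metric of positive or negative flag curvature to be Riemannian, by work of Foulon \cite{Foulon2}, Deng--Hou \cite{DH}, Kim \cite{Kim} and Matveev \cite{Matveev}. The second, studied by Foulon \cite{Foulon1,Foulon2}, asks only that
\[
D_{\dot\gamma}R_{\dot\gamma}=0
\]
along every geodesic $\gamma$, where $R$ is the Jacobi operator. We then say that the metric has \emph{parallel curvature}. Such a metric need not have any local isometries. Every metric of constant flag curvature is an example, including the Hilbert metric of any smooth strongly convex domain. Rigidity in this class is therefore a global matter.

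Foulon proved that a closed reversible Finsler manifold with parallel \emph{negative} curvature is Riemannian, extending a theorem of Akbar-Zadeh \cite{AZ}. In positive curvature he announced only partial results on the two-sphere \cite{Foulon2}. The case of constant positive curvature was later settled by Bryant \cite{Bryant2} in dimension two and by Kim--Min \cite{KM} in all dimensions. To our knowledge the case of non-constant curvature has remained open. Our main result settles it.

\begin{thm}\label{T-main}
Let $(M,F)$ be a closed connected reversible Finsler manifold of dimension $n\geq2$ with parallel curvature. Suppose there is a vector $v\neq0$ such that all flags with pole $v$ have positive curvature. Then $F$ is Riemannian, and the universal cover of $M$ is a compact rank one symmetric space.
\end{thm}

Together with Foulon's theorem this gives the following.

\begin{cor}\label{C-main}
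A closed connected reversible Finsler manifold with parallel curvature and nowhere vanishing flag curvature is a Riemannian locally symmetric space of rank one.
\end{cor}

Neither hypothesis can be dropped. Compact symmetric spaces of higher rank carry reversible non-Riemannian metrics with parallel nonnegative curvature (see \cite{Matveev}). The metrics of Katok and Ziller \cite{Katok,Ziller} are not reversible and have parallel positive curvature, by Foulon--Matveev \cite{FM}. Without reversibility we can still determine the curvature and the cohomology.

\begin{thm}\label{T-structure}
Let $(M,F)$ be as in Theorem \ref{T-main}, but not necessarily reversible. Then the eigenvalues of the Jacobi operator are positive constants, and the geodesic flow is the Reeb flow of a Sasaki structure on the unit tangent bundle. If the flag curvature is not constant, then after scaling:
\begin{enumerate}
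\item the eigenvalues are $1$ and $4$, with multiplicities $n-d$ and $d-1$, where $d\in\{2,4,8\}$;
\item the universal cover has the integral cohomology ring of $\mathbb{CP}^{n/2}$, $\mathbb{HP}^{n/4}$ or $\mathbb{OP}^2$ respectively, and all its geodesics minimize exactly up to length $\pi/2$.
\end{enumerate}
\end{thm}

A metric is \emph{geodesically reversible} if every geodesic, run backwards, is a geodesic up to parametrization. Bryant \cite{Bryant1} constructed non-Riemannian metrics of constant curvature on $S^n$ whose geodesics are the great circles. These have no analogue in non-constant curvature.

\begin{thm}\label{T-geodesic}
If the flag curvature is not constant, Theorem \ref{T-main} holds with ``reversible'' replaced by ``geodesically reversible''.
\end{thm}

We recall how the known cases are proved. Foulon's argument uses the Anosov property of the geodesic flow, which has no counterpart here. Bryant's argument uses Zoll projective structures on surfaces. Kim and Min use Santal\'o's inequality and the volume of a sphere with closed geodesics, which was computed by Weinstein \cite{Weinstein} and Yang \cite{Yang1}. We take from them the idea of forcing equality in Santal\'o's inequality. Two difficulties arise when the curvature is not constant.

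The first is that there is no holonomy group to constrain the eigenvalues of $R$. A priori they may vary from one geodesic to another and have irrational ratios, and the geodesics need not close. We use the fact that the geodesic flow is isometric for a suitable metric on the unit tangent bundle. In constant curvature this was exploited in \cite{BFIMZ}, and the transverse K\"ahler structure was found by Bryant \cite{Bryant1}. Recurrence of the flow makes the eigenvalues constant. The conjugate loci then have constant order, as in the theory of Allamigeon and Warner (see \cite{Warner} and \cite[Chapter 5]{Besse}). Comparing the first two conjugate loci yields the ratio $1:4$.

The second difficulty is the volume. Yang \cite{Yang2} computed it for Blaschke manifolds of the homotopy type of $\mathbb{CP}^r$. Reznikov \cite{Rez1,Rez2} computed it for Zoll manifolds \emph{homeomorphic} to $\mathbb{HP}^r$ or $\mathbb{OP}^2$. We know only the cohomology ring of $M$, and our metric is not yet Riemannian. For the latter reason the recently announced proof of the Blaschke conjecture \cite{OAI} does not apply either. We prove the lower bound we need directly. Shrinking all closed geodesics equivariantly gives a map to $M$ from a sphere bundle over the space of geodesics. This map determines the relevant cohomology ring up to a few integers. We restrict these using the homotopy fibre of the map and the Steenrod powers modulo $3$.

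The paper is organized as follows. Section \ref{S-2} fixes notation. Section \ref{S-3} proves Theorems \ref{T-main} and \ref{T-geodesic}, assuming two technical results. The first, which contains Theorem \ref{T-structure}(1) and (2), is proved in Section \ref{S-4} along with the rest of that theorem. The second is the volume bound, proved in Section \ref{S-5}. Section \ref{S-6} lists some remaining questions.

\section{Preliminaries in Finsler geometry}\label{S-2}

\subsection{The geodesic flow}

A Finsler metric $F$ is positively homogeneous, smooth and positive off the zero section, and has positive definite fundamental tensor $g_v=\frac12\mathrm{Hess}_vF^2$. It is \emph{reversible} if $F(-v)=F(v)$. Let $p:SM\to M$ be the unit tangent bundle, with fibres $S_x$. The Hilbert form $\eta_v=g_v(v,dp\,\cdot)$ is a contact form. Its Reeb flow $\phi_t$ is the geodesic flow, and we put $\gamma_v(t)=p(\phi_tv)$. The Legendre map $v\mapsto g_v(v,\cdot)$ identifies $SM$ with the bundle of rays in $T^*M$. A unit vector is \emph{normal} to a submanifold if its Legendre image annihilates the tangent space.

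Along a geodesic $\gamma$ there is a covariant derivative, denoted by a prime, which preserves $g_{\dot\gamma}$. The Jacobi operator $R_v$ is a $g_v$-symmetric endomorphism of $v^\perp$, and its quadratic form gives the flag curvatures with pole $v$. Normal Jacobi fields satisfy $J''+RJ=0$. Their initial data identify $\cD_v=\ker\eta_v$ with $v^\perp\oplus v^\perp$, so that $T_vS_x=0\oplus v^\perp$ and
\[
d\phi_t(J(0),J'(0))=(J(t),J'(t)),
\]
\[
d\eta\big((u_1,w_1),(u_2,w_2)\big)=g_v(w_1,u_2)-g_v(w_2,u_1).
\]
We write $w(t)$ for the parallel translate of $w\in v^\perp$ along $\gamma_v$. If the curvature is parallel and $R_vw=\lambda^2w$ with $\lambda>0$, then
\begin{equation}\label{E-jacobi}
d\phi_t(0,w)=\big(\lambda^{-1}\sin(\lambda t)\,w(t),\ \cos(\lambda t)\,w(t)\big).
\end{equation}

A \emph{Sasaki structure} with contact form $\eta$ is a complex structure $I$ on $\cD$, invariant under the Reeb flow, such that $d\eta(\cdot,I\cdot)$ is symmetric and positive definite and $\cD^{1,0}$ is closed under brackets.

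\subsection{Two volumes}

Let $\omega_n$ be the volume of the Euclidean unit ball, $K_x\subset T_xM$ the unit ball of $F$, and $K_x^\circ\subset T_x^*M$ its polar. The \emph{Busemann density} $\fm$ gives each $K_x$ the volume $\omega_n$, and $\Vol_B=\int_M\fm$. The Liouville measure $d\mu=|\eta\wedge(d\eta)^{n-1}|/(n-1)!$ is flow invariant. The \emph{Holmes--Thompson volume} is
\[
\Vol_{HT}=\frac{\mu(SM)}{n\omega_n}=\int_M\frac{|K_x|\,|K_x^\circ|}{\omega_n^2}\,\fm .
\]
The Blaschke--Santal\'o inequality says that $|K||K^\circ|\leq\omega_n^2$ for a convex body $K=-K$, with equality only for ellipsoids (see \cite{Schneider}). This gives:

\begin{lem}\label{L-santalo}
If $F$ is reversible, then $\Vol_{HT}\leq\Vol_B$, with equality only if $F$ is Riemannian.
\end{lem}

Suppose that every orbit of $\phi_t$ has least period $\pi$. Then $q:SM\to N=SM/S^1$ is a principal circle bundle. Let $e\in H^2(N;\Z)$ be its Euler class. Since $\eta$ is a connection form, we have Weinstein's formula \cite{Weinstein}
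\begin{equation}\label{E-weinstein}
\Vol_{HT}=\frac{\pi^n}{n!\,\omega_n}\Big|\int_Ne^{n-1}\Big|.
\end{equation}
In particular $\int_Ne^{n-1}\neq0$.

\subsection{The models and the normalization}

Let $n=rd$ with $d\in\{2,4,8\}$, and $r=2$ if $d=8$. The corresponding projective space, with curvature between $1$ and $4$, has volume
\[
V_{n,d}=n\omega_n\int_0^{\pi/2}\sin^{n-1}t\,\cos^{d-1}t\,dt=\frac{\pi^{n/2}\,\Gamma(d/2)}{\Gamma((n+d)/2)}.
\]
Hence the number $s_{n,d}=n!\,\omega_nV_{n,d}/\pi^n$ is given by
\begin{equation}\label{E-model}
s_{2r,2}=\binom{2r}{r},\qquad s_{4r,4}=\frac1{2r+1}\binom{4r}{2r},\qquad s_{16,8}=78.
\end{equation}

Lemma \ref{L-constant} below shows that, under the hypotheses of Theorem \ref{T-structure}, the eigenvalues of $R$ are positive constants. The universal cover is then compact by the Bonnet--Myers theorem. If the flag curvature is not constant, we may therefore pass to the cover and rescale to reach the following situation.

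\begin{defi}
A closed simply connected Finsler manifold with parallel curvature is \emph{normalized} if the eigenvalues of $R$ on $SM$ are positive constants, not all equal, and the largest is $4$.
\end{defi}

\section{Proof of the main theorem}\label{S-3}

We use two results, proved in Sections \ref{S-4} and \ref{S-5} respectively. Neither assumes reversibility.

\begin{prop}\label{P-structure}
Let $(M,F)$ be normalized. Then $n=rd$ with $r\geq2$ and $d\in\{2,4,8\}$, where $r=2$ if $d=8$, and the following hold for every $x\in M$.
\begin{enumerate}
\item[(a)] The eigenvalues of $R$ are $1$ and $4$, with multiplicities $n-d$ and $d-1$.
\item[(b)] $B_x=\{\gamma_v(\pi/2):v\in S_x\}$ is a closed connected submanifold of codimension $d$, and $\phi_{\pi/2}(S_x)$ is the set of its unit normal vectors.
\item[(c)] The map $(v,t)\mapsto\gamma_v(t)$ is a diffeomorphism from $S_x\times(0,\pi/2)$ onto $M\setminus(\{x\}\cup B_x)$, and $\dist(x,\gamma_v(t))=t$ for $0\leq t\leq\pi/2$.
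\item[(d)] $H^*(M;\Z)=\Z[\alpha]/(\alpha^{r+1})$ with $\deg\alpha=d$, and $B_x$ is Poincar\'e dual to $\pm\alpha$.
\item[(e)] The point $\psi(x)=\gamma_v(\pi)$ does not depend on $v\in S_x$.
\end{enumerate}
\end{prop}

\begin{thm}\label{T-volume}
If $(M,F)$ is normalized and $\phi_\pi=\id$, then $\Vol_{HT}\geq V_{n,d}$.
\end{thm}

When $\phi_\pi=\id$, part (c) shows that $\gamma_v(t)\neq\gamma_v(0)$ for $0<t<\pi$. (For $t>\pi/2$, apply it to the segment from $\gamma_v(t)$ to $\gamma_v(\pi)$.) So all geodesics are simple closed curves of length $\pi$, and \eqref{E-weinstein} applies.

\subsection{The Busemann volume}

\begin{prop}\label{P-busemann}
If $(M,F)$ is normalized, then $\Vol_B\leq V_{n,d}$.
\end{prop}

\begin{proof}
Write the volume density of $g_v$ as $\rho(v)\,\fm$, and let $d\nu_x$ be the Riemannian measure induced on $S_x$ by the fundamental tensor. Then $d\mu=\rho\,d\nu_x\,\fm$. The measure $\rho^{-1}d\nu_x$ is the contraction of $\fm_x$ with the radial vector, so its total mass is $n\omega_n$. Hence
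\begin{equation}\label{E-rho}
\int_{SM}\rho^{-2}\,d\mu=n\omega_n\Vol_B .
\end{equation}
Put $j(t)=\sin^{n-d}t\,(\frac12\sin2t)^{d-1}=\sin^{n-1}t\cos^{d-1}t$. By \eqref{E-jacobi} and Proposition \ref{P-structure}(a),(c), for every $x$ we have
\[
\Vol_B=\int_0^{\pi/2}\int_{S_x}j(t)\,\rho(\phi_tv)^{-1}\,d\nu_x(v)\,dt .
\]
Integrate in $x$ against $\fm$. The Cauchy--Schwarz inequality, the invariance of $\mu$ and \eqref{E-rho} give
\[
\Vol_B^2=\int_0^{\pi/2}j(t)\int_{SM}\frac{d\mu(v)}{\rho(v)\rho(\phi_tv)}\,dt\leq V_{n,d}\Vol_B. \qedhere
\]
\end{proof}

\subsection{Reversibility}

\begin{lem}\label{L-periodic}
Let $(M,F)$ be normalized and geodesically reversible. Then the reverse of a geodesic segment of length $\pi/2$ has length $\pi/2$, and $\phi_\pi=\id$.
\end{lem}

\begin{proof}
Two points of a geodesic are conjugate exactly when some variation through geodesics has a variation field which, modulo the tangent direction, is not identically zero and vanishes at both points. This condition involves only unparametrized geodesics, so it is preserved by reversal. The first conjugate point along any geodesic occurs at length $\pi/2$. This proves the first claim, and shows that $y\in B_x$ if and only if $x\in B_y$.

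Let $y=\gamma_v(\pi/2)\in B_x$. Then $\psi(x)=\gamma_v(\pi)$ lies in $B_y$, so $y\in B_{\psi(x)}$. Thus $B_x\subset B_{\psi(x)}$. Both are closed connected submanifolds of the same dimension, so they are equal. By Proposition \ref{P-structure}(b), $B_x$ determines $S_x$, and so $\psi(x)=x$. Now $\phi_\pi$ preserves both $p$ and $\eta$. Hence $v$ and $\phi_\pi v$ have the same Legendre image, and they are equal.
\end{proof}

The symmetrization argument in the next proof is due to \'Alvarez Paiva \cite{AP}.

\begin{lem}\label{L-reversible}
A normalized geodesically reversible metric is reversible.
\end{lem}

\begin{proof}
Put $\bar F(v)=F(-v)$ and $F_s=(F+\bar F)/2$. The Euler--Lagrange operator is linear in the Lagrangian, so $F$, $\bar F$ and $F_s$ have the same oriented unparametrized geodesics. These are simple closed curves of length $\pi$ for all three metrics. They define the same oriented circle fibration of the bundle of tangent rays. By \eqref{E-weinstein}, $F$ and $F_s$ have equal Holmes--Thompson volumes.

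The polar unit ball of $F_s$ is the Minkowski sum $\frac12K_x^\circ+\frac12(-K_x^\circ)$. By the Brunn--Minkowski inequality its volume is at least $|K_x^\circ|$, with equality only if $-K_x^\circ$ is a translate of $K_x^\circ$ \cite{Schneider}. Therefore $\theta=F-\bar F$ is a one-form. Every geodesic is an extremal of $\int\theta$, so $d\theta=0$, and $\theta=df$ for some function $f$.

By Lemma \ref{L-periodic}, $f(y)=f(x)$ whenever $y\in B_x$. Any two submanifolds $B_x$ and $B_{x'}$ meet, since $\alpha^2\neq0$. So $f$ is constant and $F=\bar F$.
\end{proof}

\subsection{The main argument}

\begin{proof}[Proof of Theorems \ref{T-main} and \ref{T-geodesic}]
By Lemma \ref{L-constant} the flag curvature is positive, and we may assume that $M$ is simply connected. A reversible metric of constant positive flag curvature on such a manifold is round \cite{Bryant2,KM}. So we may assume that $(M,F)$ is normalized. Under the hypotheses of either theorem, Lemmas \ref{L-periodic} and \ref{L-reversible} show that $\phi_\pi=\id$ and that $F$ is reversible. Theorem \ref{T-volume}, Lemma \ref{L-santalo} and Proposition \ref{P-busemann} give
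\[
V_{n,d}\leq\Vol_{HT}\leq\Vol_B\leq V_{n,d}.
\]
Hence $F$ is Riemannian. For a Riemannian metric, the identity $(\nabla_vR)(\cdot,v)v=0$ for all $v$ is classically equivalent to $\nabla R=0$. So $M$ is a symmetric space, and it has rank one because its curvature is positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C-main}]
The space of flags is connected, so the flag curvature has a fixed sign. Apply Theorem \ref{T-main} if it is positive, and Foulon's theorem \cite{Foulon1,Foulon2} if it is negative.
\end{proof}

\section{Structure of metrics with parallel positive curvature}\label{S-4}

\subsection{The eigenvalues and the Sasaki structure}

In this subsection $(M,F)$ satisfies the hypotheses of Theorem \ref{T-structure}.

\begin{lem}\label{L-constant}
The eigenvalues of $R_v$ are positive and independent of $v\in SM$.
\end{lem}

\begin{proof}
Let $U$ be a component of the nonempty open set $\{v:R_v>0\}$. It is flow invariant. Give $U$ the Riemannian metric for which the Reeb field is a unit vector orthogonal to $\cD$ and
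\begin{equation}\label{E-metric}
|(u,w)|^2=g_v(R_v^{1/2}u,u)+g_v(R_v^{-1/2}w,w).
\end{equation}
Since $R$ is parallel, the Jacobi equation shows that $\phi_t$ acts by isometries.

The spectrum of $R$ is constant on the closure in $SM$ of an orbit. So the orbits in $U$ have compact closure in $U$. The isometry group of a connected Riemannian manifold, complete or not, is a Lie group acting smoothly and properly (see \cite[Theorems I.4.7 and VI.3.4]{KN}). Hence $\{\phi_t\}$ has compact closure in this group, and there are times $T_j\to\infty$ with $\phi_{T_j}\to\id$ in $C^1_{\rm loc}(U)$.

Let $\lambda_1^2\leq\dots\leq\lambda_{n-1}^2$ be the eigenvalues, with $\lambda_i$ positive and continuous on $U$. By \eqref{E-jacobi}, $\sin(T_j\lambda_i)\to0$ locally uniformly. If $\lambda_i$ were not constant along some compact path, the values of $T_j\lambda_i$ on that path would fill an interval of length tending to infinity. This is impossible, so each $\lambda_i$ is constant on $U$. Then $U$ is closed, and $U=SM$.
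\end{proof}

\begin{prop}\label{P-sasaki}
The formula $I(u,w)=(R^{-1/2}w,-R^{1/2}u)$ defines a Sasaki structure on $(SM,\eta)$.
\end{prop}

\begin{proof}
The tensor $I$ is flow invariant, $I^2=-1$, and $d\eta(\cdot,I\cdot)$ is the metric \eqref{E-metric}. Choose a smooth local frame $w_a$ of $v^\perp$ with $Rw_a=\lambda_a^2w_a$. The fields $Z_a=\frac12\big((0,w_a)-iI(0,w_a)\big)$ span $\cD^{1,0}$. By \eqref{E-jacobi}, for each fixed $t$ the fields
\[
W_a=e^{i\lambda_at}Z_a+e^{-i\lambda_at}\bar Z_a
\]
span the image of the vertical distribution under $\phi_t$. This distribution is integrable and Legendrian, so $d\eta([W_a,W_b],W_c)=0$ for all $t$. The left side is a finite sum of exponentials in $t$. Its coefficient at the highest frequency $\lambda_a+\lambda_b+\lambda_c$ is $d\eta([Z_a,Z_b],Z_c)$, which must therefore vanish. Also $\eta([Z_a,Z_b])=-d\eta(Z_a,Z_b)=0$. Since $\cD^{1,0}$ is Lagrangian for $d\eta$, it contains $[Z_a,Z_b]$.
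\end{proof}

\subsection{The conjugate loci}

Now let $(M,F)$ be normalized, so that $n\geq3$. Fix $x$ and put $f_t(v)=\gamma_v(t)$ for $v\in S_x$. By \eqref{E-jacobi}, the kernel of $df_t$ is the sum of the eigenspaces with $\sin(\lambda_it)=0$. Its dimension does not depend on $v$. Let
\[
0=t_0<t_1=\pi/2<t_2<\cdots
\]
be the times at which this dimension is positive, and let $k_j$ be the dimension at $t_j$.

\begin{lem}\label{L-focal}
The map $f_{t_j}$ is the composition of a submersion $S_x\to B_j$ onto a closed connected manifold of dimension $n-1-k_j$ and an immersion $B_j\to M$. The map $\phi_{t_j}$ and the Legendre map identify $S_x\to B_j$ with the conormal sphere bundle of this immersion.
\end{lem}

\begin{proof}
Let $B_j$ be the space of connected components of the fibres of $f_{t_j}$. It is compact and Hausdorff, as it is for any continuous map between compact Hausdorff spaces. The components are the leaves of the foliation $\ker df_{t_j}$. A small transversal is embedded by $f_{t_j}$, so it meets each leaf at most once. These transversals are charts for $B_j$, and the factorization follows.

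Since $\phi_{t_j}(S_x)$ is Legendrian, $\phi_{t_j}v$ is normal to $B_j$. This defines a map from $S_x$ to the conormal sphere bundle. It is an injective immersion, because its composition with the natural map to $SM$ is $\phi_{t_j}|_{S_x}$. The target has dimension $n-1$, and it is connected since $k_j\geq1$. So the map is a diffeomorphism.
\end{proof}

Let $M_j$ be obtained from $S_x\times[t_j,t_{j+1}]$ by collapsing the two ends onto $B_j$ and $B_{j+1}$. By Lemma \ref{L-focal} it is a union of two disc bundles, hence a closed connected topological $n$-manifold.

\begin{lem}\label{L-shell}
The map $f:M_j\to M$ induced by $(v,t)\mapsto f_t(v)$ is a homeomorphism.
\end{lem}

\begin{proof}
It suffices to show that $f$ is locally injective. It is then a covering, by invariance of domain and compactness, and $M$ is simply connected. Away from the two ends $f$ is a local diffeomorphism.

Near a point of $B_j$, choose coordinates $(y,z)$ on $M$ in which the local branch of $B_j$ is $\{z=0\}$, with $z\in\R^{k_j+1}$. By Lemma \ref{L-focal}, we can parametrize $(v,t)$ by $y$, a conormal direction $\xi\in S^{k_j}$, and $s=t-t_j\geq0$. Then
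\[
f(y,\xi,s)=\big(y+O(s),\ s\,u(y,\xi,s)\big)
\]
with $u$ smooth. Here $u(y,\xi,0)$ is the gradient at $\xi$ of the dual norm $F^*$ restricted to the conormal space. This restriction is strongly convex, so $\xi\mapsto u(y,\xi,0)/|u(y,\xi,0)|$ is a diffeomorphism of $S^{k_j}$.

In the polar coordinates $(y,z/|z|,|z|)$, the map $f$ therefore extends smoothly to $s=0$. The extension is injective on $\{s=0\}$ and has invertible differential there. So it is injective near each compact set $\{y\}\times S^{k_j}\times\{0\}$, and it maps $\{s>0\}$ into $\{z\neq0\}$. This proves local injectivity along $B_j$. The same argument with $s=t_{j+1}-t$ applies along $B_{j+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-structure}]
Put $d=k_1+1$. The eigenvalues are not all equal, so $2\leq d<n$. Since $B_0$ is a point, $M\cong M_0$ is obtained from $B_1$ by attaching one $n$-cell, and $B_1$ is embedded. This gives (b) and the first part of (c). A minimizing geodesic has length at most $\pi/2$, since that is the first conjugate time. The statement about distances then follows from the injectivity of $M_0\to M$.

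Now compare $M_0$ with $M_1$, using coefficients in $\F_2$. For $1\leq i\leq n-2$, the first description gives $H_i(M)\cong H_i(B_1)$. The two disc bundles forming $M_1$ meet in a sphere $S^{n-1}$, so in the same range the Mayer--Vietoris sequence gives
\[
H_i(M)\cong H_i(B_1)\oplus H_i(B_2).
\]
Thus $H_i(B_2)=0$ for $1\leq i\leq n-2$. But $B_2$ is a closed connected manifold of dimension at most $n-2$, so it is a point. This means that $\lambda_it_2\in\pi\Z$ for all $i$. The largest $\lambda_i$ is $2$ and $\pi/2<t_2\leq\pi$, so $t_2=\pi$. Hence every $\lambda_i$ is $1$ or $2$. This proves (a) and (e).

The rest is the classical Bott--Samelson argument \cite[Chapter 7]{Besse}. The sphere bundle $S^{d-1}\to S^{n-1}\to B_1$ shows that $B_1$ is simply connected. Its Gysin sequence gives $n=rd$ and $H^*(B_1;\Z)=\Z[\epsilon]/(\epsilon^r)$, where $\epsilon$ is the Euler class. The space $M_0$ is the Thom space of this bundle, which gives (d). Since $\alpha^2\neq0$ modulo $2$, Adams' theorem on the Hopf invariant \cite{Adams} gives $d\in\{2,4,8\}$. If $d=8$, then modulo $3$ we have $\alpha^3=\cP^4\alpha=\cP^1\cP^3\alpha=0$, so $r=2$.
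\end{proof}

Theorem \ref{T-structure} follows from Lemma \ref{L-constant} and Propositions \ref{P-sasaki} and \ref{P-structure}.

\section{The volume bound}\label{S-5}

In this section $(M,F)$ is normalized and $\phi_\pi=\id$. Cohomology has integer coefficients unless stated otherwise, and pullbacks from $N$ are often omitted. By \eqref{E-weinstein}, Theorem \ref{T-volume} is the inequality
\begin{equation}\label{E-goal}
\Big|\int_Ne^{n-1}\Big|\geq s_{n,d}.
\end{equation}

\subsection{Shrinking the closed geodesics}

Suppose $R_vw=4w$. Then \eqref{E-jacobi} and $\phi_\pi=\id$ give $w(\pi)=w$. So parallel transport lifts the circle action to the $4$-eigenbundle of $R$, which descends to a bundle $\cV$ of rank $d-1$ over $N$. It is orientable, because $N$ is simply connected. Let $L$ be the plane bundle over $N$ with unit circle bundle $SM$, and put
\[
Y=S(\cV),\qquad P=S(\cV\oplus L),\qquad \tilde Y=Y\times_NSM .
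\]
Thus $\tilde Y$ consists of the pairs $(v,w)$ with $w$ a unit $4$-eigenvector of $R_v$, and $Y=\tilde Y/S^1$. The $S^d$-bundle $P$ is the fibrewise join of $SM$ and $Y$. It is obtained from $\tilde Y\times[0,1]$ by collapsing the two ends onto $SM$ and $Y$.

\begin{lem}\label{L-Psi}
There is a continuous map $\Psi:P\to M$ such that $\Psi|_{SM}=p$ and $\Psi^*\alpha$ restricts to a generator of $H^d(S^d)$ on each fibre of $P\to N$.
\end{lem}

\begin{proof}
Let $\Lambda=H^1(\R/\pi\Z,M)$, and let $\Omega_x$ be the subspace of loops based at $x$. On both spaces the energy $\cE(c)=\int_0^\pi F(\dot c)^2dt$ has locally Lipschitz differential and satisfies the Palais--Smale condition \cite{Mercuri,CJM}. Write $\Lambda^-$ and $\Omega_x^-$ for the subsets where $\cE<\pi$. Loops in these subsets have length less than $\pi$, so the only critical points there are constant loops.

The negative gradient flow therefore deforms any compact subset of $\Lambda^-$ into loops of arbitrarily small energy. We then contract such a loop linearly to its mean value in a Euclidean embedding of $M$, projecting back to $M$. The whole deformation is $S^1$-equivariant, stays in $\Lambda^-$, and fixes the constant loops. In particular $M\to\Lambda^-$ is a weak homotopy equivalence. Similarly $\Omega_x^-$ is weakly contractible.

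Let $\Exp$ be the exponential map of an auxiliary Riemannian metric. For $R_vw=4w$ and $|w|\leq1$, put
\[
c_{v,w}(t)=\Exp_{\gamma_v(t)}(\varepsilon w(t)).
\]
The index form of a field $h(t)w(t)$ is $|w|^2\int_0^\pi(h'^2-4h^2)\,dt$. So for small $\varepsilon>0$ we have $c_{v,w}\in\Lambda^-$ whenever $w\neq0$. For $(v,w)\in\tilde Y$, follow the loops $c_{v,sw}$ from $\gamma_v$ to $c_{v,w}$, and then deform to a constant loop as above. This gives an equivariant map $\tilde Y\times[0,1]\to\Lambda$. Evaluate it at $t=0$. At one end we get $p(v)$, and at the other an $S^1$-invariant map. So it descends to a map $\Psi:P\to M$.

Fix $v\in S_x$. On the fibre of $P$ over $q(v)$, the map $\Psi$ is swept out by a family of loops $(D^{d-1},\partial D^{d-1})\to(\Lambda,M)$. Since $M\to\Lambda^-$ is a weak equivalence, the homotopy class of this family depends only on the homotopy class of
\[
(D^{d-1},\partial D^{d-1})\to(\Lambda,\Lambda^-),\qquad w\mapsto c_{v,w}.
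\]
The index form is negative for $h=1-s+s\sin t$ and $0\leq s\leq1$, since $h\geq\sin t$ and $|h'|\leq|\cos t|$ on $[0,\pi]$. So for small $\varepsilon$ we may replace $w(t)$ by $\sin t\,w(t)$, and then contract the boundary loops inside $\Omega_x^-$.

In the new family every loop is based at $x$, and every loop other than $\gamma_v$ is shorter than $\pi$. For $y\in B_x$ we have $\dist(x,y)=\dist(y,x)=\pi/2$, so these shorter loops miss $B_x$. The swept sphere therefore meets $B_x$ only at $w=0$, $t=\pi/2$. Its tangent space there is spanned by $\dot\gamma_v$ and the $4$-eigenspace. By \eqref{E-jacobi}, the tangent space of $B_x$ is the $1$-eigenspace. The intersection is transverse, so $\alpha$ takes the value $\pm1$ on the sphere.
\end{proof}

Put $z=\Psi^*\alpha$. Then $z^{r+1}=0$. The submanifold $Y\subset P$ is the transverse zero set of the tautological section of $L$. Integration over the fibres therefore gives
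\begin{equation}\label{E-fibre}
\int_{Y/N}z=\pm\int_{P/N}z\,e=\pm e .
\end{equation}

\begin{proof}[Proof of \eqref{E-goal} when $d=2$]
Here $Y$ consists of two antipodal sections of $P$. Let $a,\bar a\in H^2(N)$ be the restrictions of $z$ to them. Then $a^{r+1}=\bar a^{r+1}=0$, and $a-\bar a=\pm e$ by \eqref{E-fibre}. The complement of either section retracts onto the other, so $(z-a)(z-\bar a)=0$.

By the Leray--Hirsch theorem, $1$ and $z$ form a basis of $H^*(P)$ over $H^*(N)$. The coefficient of $z$ in $z^{r+1}=0$ is $\sum_{i=0}^ra^i\bar a^{r-i}$, so this sum vanishes. Multiplying it by $a^{r-1}$ gives $a^{r-1}\bar a^r=-a^r\bar a^{r-1}$. Hence
\[
e^{2r-1}=\pm\binom{2r-1}{r}\big(a^r\bar a^{r-1}-a^{r-1}\bar a^r\big)=\pm\binom{2r}{r}a^r\bar a^{r-1}.
\]
Thus $\int_Ne^{n-1}$ is a nonzero multiple of $s_{2r,2}$.
\end{proof}

From now on $d=4$ or $d=8$.

\subsection{The cohomology of the space of geodesics}

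The Euler characteristic of $M$ is $r+1$. By the Gysin sequence of $p$, the even cohomology of $SM$ is $\Z[\alpha]/(\alpha^{r+1},(r+1)\alpha^r)$, and its odd cohomology vanishes below degree $n+d-1$.

Now use the Gysin sequence of $q$. Upward induction shows that $H^j(N)=0$ for odd $j<n+d-1$. For odd $j>n$, multiplication by $e$ is injective on $H^j(N)$, so these groups vanish too. By Poincar\'e duality, $H^*(N)$ is then torsion free. For even $j\leq n+d-2$ we obtain exact sequences
\begin{equation}\label{E-gysin}
0\to H^{j-2}(N)\xrightarrow{\ e\ }H^j(N)\to H^j(SM)\to0 .
\end{equation}
Let $A\in H^d(N)$ be any class with $q^*A=p^*\alpha$. It follows from \eqref{E-gysin} that
\begin{equation}\label{E-ring}
H^*(N)=\Z[e,A]/(\varrho)\qquad\text{in degrees}\leq n+d-2,
\end{equation}
where $\varrho$ is the unique relation of degree $n$ with $\varrho\equiv(r+1)A^r$ modulo $e$.

The Euler class of $\cV$ has odd degree, so it vanishes. Hence $H^*(Y)$ has a basis $1,\beta$ over $H^*(N)$, where $\beta\in H^{d-2}(Y)$ restricts to a generator on the fibres. Put $a=z|_Y$. By \eqref{E-fibre}, after choosing the sign of $\beta$, we have
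\[
a=e\beta+A\qquad\text{for some }A\in H^d(N).
\]
The map $\Psi$ is a homotopy between the bundle projection $\tilde Y\to M$ and the composition of $\tilde Y\to Y$ with $\Psi|_Y$. Since $e$ vanishes on $\tilde Y$, it follows that $q^*A=p^*\alpha$. We use this $A$ in \eqref{E-ring}.

For degree reasons there are integers $c_1,c_2,c_3$ with
\begin{equation}\label{E-beta}
\beta^2=c_1e^{d/2-1}\beta+c_2e^{d/2-2}A+c_3e^{d-2}.
\end{equation}
Adding a multiple of $e^{d/2-1}$ to $\beta$, and changing $A$ accordingly, we may assume $c_1\in\{0,1\}$. Put $E=e^{d/2}$. Multiplied by $e^2$, the relation \eqref{E-beta} becomes $a^2-\sigma a+\tau=0$, where
\begin{equation}\label{E-sigma}
\sigma=2A+c_1E,\qquad \tau=A^2+(c_1-c_2)AE-c_3E^2 .
\end{equation}

Define $h_0=1$, $h_1=\sigma$ and $h_{j+1}=\sigma h_j-\tau h_{j-1}$. Then
\[
0=a^{r+1}=h_ra-\tau h_{r-1}.
\]
The coefficient of $\beta$ gives $eh_r=0$, and so $h_r=0$ by \eqref{E-gysin}. Then $\tau h_{r-1}=0$ as well. Thus
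\begin{equation}\label{E-relations}
h_r=h_{r+1}=0\qquad\text{in }H^*(N).
\end{equation}
As a polynomial, $h_r\equiv(r+1)A^r$ modulo $e$. So $\varrho=h_r$.

\subsection{Integrality}

\begin{lem}\label{L-coprime}
Set $e=1$ in \eqref{E-sigma}. For every prime $\ell$, the resulting polynomials $\sigma(A)$ and $\tau(A)$ have no common root in $\overline{\F}_\ell$.
\end{lem}

\begin{proof}
We use coefficients in $\F_\ell$. Let $\Phi$ be the homotopy fibre of $\Psi|_Y:Y\to M$, and let $\tilde\Phi\to\Phi$ be the circle bundle pulled back from $\tilde Y\to Y$. Then $\tilde\Phi$ is the homotopy fibre of a map $\tilde Y\to M$ homotopic to the bundle projection. So it has the homotopy type of an $S^{d-2}$-bundle over $S^{n-1}$. Its cohomology has dimension four, with generators in degrees
\[
0,\qquad d-2,\qquad n-1,\qquad n+d-3 .
\]
The first two generators are the restrictions of $1$ and $\beta$.

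The class $e$ is nilpotent on $\Phi$, because it is pulled back from $N$. By the Gysin sequence, the kernel and cokernel of multiplication by $e$ on $H^*(\Phi)$ have total dimension four. Hence $H^*(\Phi)$ is finite dimensional, and the kernel and cokernel each have dimension two. The cokernel is spanned by $1$ and $\beta$, and the kernel lies in degrees $n-2$ and $n+d-4$.

This has two consequences. First, $H^j(\Phi)=0$ for $j>n+d-4$. Second, $H^*(Y)\to H^*(\Phi)$ is onto, so the Leray--Hirsch theorem gives $H^*(\Phi)=H^*(Y)/(a)$. Therefore
\[
e^{(n+d-2)/2}\in a\,H^{n-2}(Y).
\]
By \eqref{E-ring}, this power of $e$ lies in the ideal of $\F_\ell[e,A,\beta]$ generated by $a$, $h_r$ and the relation \eqref{E-beta}. If $A_0$ were a common root of $\sigma$ and $\tau$, all three generators would vanish at $(e,A,\beta)=(1,A_0,-A_0)$. This is a contradiction.
\end{proof}

\begin{prop}\label{P-kappa}
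We have $\sigma=2A+E$ and
\begin{equation}\label{E-quadratic}
E^2=\kappa\,\sigma E+(4\tau-\sigma^2),
\end{equation}
where $\kappa$ is an integer with $|\kappa|\geq2$ if $d=4$, and $|\kappa|\geq6$ if $d=8$.
\end{prop}

\begin{proof}
If $c_1=0$, then $\sigma$ vanishes identically modulo $2$, contrary to Lemma \ref{L-coprime}. So $c_1=1$. Put $\kappa=2c_2$ and $\delta=2c_2-4c_3-1$. By \eqref{E-sigma},
\[
\sigma^2-4\tau=\kappa\,\sigma E-\delta E^2 .
\]
The integer $\delta$ is odd. If an odd prime $\ell$ divided it, then $A=-1/2$ would be a common root of $\sigma$ and $\tau$ modulo $\ell$. Hence $\delta=\pm1$.

Put $b=2\beta-e^{d/2-1}$. By \eqref{E-beta},
\[
b^2=e^{d/2-2}(\kappa\sigma-\delta E)\in H^*(N).
\]
The fibrewise antipodal map of $Y$ reverses the orientation of the fibres and preserves \eqref{E-beta}. It therefore sends $\beta$ to $e^{d/2-1}-\beta$, and $a$ to $\bar a=\sigma-a$. Both $a$ and $\bar a$ are thus pullbacks of $\alpha$, and $a-\bar a=eb$. We apply the Steenrod powers modulo $3$ to this identity.

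Suppose $d=4$. Then $\cP^1\alpha=c\,\alpha^2$ for some $c\in\F_3$, so
\[
eb\,(e^2+b^2)=\cP^1(eb)=c\,(a^2-\bar a^2)=c\,eb\,\sigma .
\]
The coefficient of $\beta$ gives $(1-\delta)e^3+(\kappa-c)e\sigma=0$ in $H^6(N;\F_3)$. There are no relations in degree $6<n$, so $\delta\equiv1\pmod3$.

Suppose $d=8$. Then $\cP^1\alpha\in H^{12}(M;\F_3)=0$ and $\cP^2\alpha=2\cP^1\cP^1\alpha=0$. So the total power $\cP$ fixes $\alpha$, and hence fixes $eb$. Since $\cP e=e(1+e^2)$, we get $e\,\cP b=eb\,(1+e^2)^{-1}$. As $\cP^3b=b^3$, the component of degree $20$ reads $eb^3=-e^7b$. The coefficient of $\beta$ gives
\[
e^3\big(\kappa\sigma+(1-\delta)E\big)=0\qquad\text{in }H^{14}(N;\F_3).
\]
There are no relations in degree $14<n$, so $\delta\equiv1$ and $\kappa\equiv0\pmod3$.

In both cases $\delta=1$, which gives \eqref{E-quadratic} and $\kappa=2+4c_3$. So $\kappa\equiv2\pmod4$, and $\kappa\equiv6\pmod{12}$ when $d=8$.
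\end{proof}

\subsection{The Euler number}

\begin{proof}[Proof of \eqref{E-goal} when $d=4$ or $d=8$]
Give $\sigma$ weight $1$ and $\tau$ weight $2$. The products $\tau^ih_j$ form a basis of $\Z[\sigma,\tau]$. By \eqref{E-relations}, the identity $\tau h_j=\sigma h_{j+1}-h_{j+2}$ and induction on $i$, they vanish in $H^*(N)$ whenever $i+j\geq r$. So every polynomial in $\sigma,\tau$ of weight $2r-1$ vanishes, and in weight $2r-2$ only the basis element $\tau^{r-1}$ can survive. Since $h_j(2\cos\theta,1)=\sin((j+1)\theta)/\sin\theta$, a polynomial $G$ of weight $2r-2$ satisfies
\[
G=\langle G\rangle\,\tau^{r-1}\ \text{ in }H^*(N),\qquad
\langle G\rangle=\frac1\pi\int_0^{2\pi}G(2\cos\theta,1)\sin^2\theta\,d\theta .
\]

Iterating \eqref{E-quadratic} gives $E^{2r-1}=G_\kappa E+G'$, where $G'$ is a polynomial in $\sigma,\tau$ of weight $2r-1$ and
\[
G_\kappa=\sum_{i=0}^{r-1}\binom{2r-2-i}{i}(\kappa\sigma)^{2r-2-2i}(4\tau-\sigma^2)^i .
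\]
Now $e^{n-1}=e^{d/2-1}E^{2r-1}$, $E=\sigma-2A$ and $\sigma\tau^{r-1}=0$. Therefore
\[
\int_Ne^{n-1}=-2\langle G_\kappa\rangle\int_Ne^{d/2-1}A\,\tau^{r-1}.
\]
The last integral is an integer, and it is nonzero because the left side is. So $|\int_Ne^{n-1}|\geq2|\langle G_\kappa\rangle|$.

At $(\sigma,\tau)=(2\cos\theta,1)$ we have $4\tau-\sigma^2=4\sin^2\theta\geq0$. Hence $\langle G_\kappa\rangle$ is positive and nondecreasing in $|\kappa|$. By Proposition \ref{P-kappa}, it remains to evaluate it at $\kappa=2$ when $d=4$, and at $\kappa=6$ when $d=8$.

For $\kappa=2$ and $\tau=1$, the roots of \eqref{E-quadratic} are $\sigma\pm2$. So $G_2=\frac14\big((\sigma+2)^{2r-1}-(\sigma-2)^{2r-1}\big)$, and
\[
2\langle G_2\rangle=\frac1\pi\int_0^{2\pi}(2+2\cos\theta)^{2r-1}\sin^2\theta\,d\theta=\frac1{2r+1}\binom{4r}{2r}.
\]
For $\kappa=6$ and $r=2$ we have $G_6=35\sigma^2+4\tau$, so $2\langle G_6\rangle=78$. These are the numbers in \eqref{E-model}. This proves \eqref{E-goal}, and with it Theorem \ref{T-volume}.
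\end{proof}

\section{Discussions}\label{S-6}

We end with two questions that this paper does not answer.

\begin{enumerate}
\item Theorem \ref{T-structure} does not classify the metrics that fail to be geodesically reversible. In non-constant curvature, the only simply connected examples we know are those of Katok and Ziller. They are obtained from the symmetric metrics by translating the unit balls along a Killing field. Are there any others? Proposition \ref{P-busemann} holds without reversibility, and so does Theorem \ref{T-volume} when $\phi_\pi=\id$. The step that fails is Lemma \ref{L-santalo}.

\item Translating the unit balls along a Killing field preserves parallel curvature \cite{FM}. In terms of Proposition \ref{P-sasaki}, it adds the lift of the Killing field to the Reeb field. Can every normalized metric be deformed in this way to one with $\phi_\pi=\id$? The analogous statement for two-spheres of constant curvature is proved in \cite{BFIMZ}. A positive answer would reduce the first question to metrics all of whose geodesics are closed of length $\pi$.
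\end{enumerate}

\end{document}
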